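\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,enumerate,hyperref}

\title[First cohomology of complex hyperbolic lattices]
{First cohomology of noncongruence complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Q}{\mathbb{Q}}
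\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\alg}[1]{\underline{#1}}

\begin{document}

\begin{abstract}
We prove that an arithmetic lattice in $\SU(n,1)$, $n\ge 2$, which comes from a noncommutative division algebra over an imaginary quadratic field has no first cohomology with coefficients in any nontrivial irreducible representation of $\SU(n,1)$. No congruence condition is imposed on the lattice. Over an arbitrary CM field the same holds up to an explicit finite list of representations, which depends only on the commensurability class. This restricts the $\ell$-adic analytic quotients of the profinite completion. The proof compares Hodge numbers with Frobenius slopes at a place where the algebra ramifies.
\end{abstract}

\maketitle

\section{Introduction}

The profinite completion $\widehat\Gamma$ of an arithmetic group with finite congruence kernel is essentially a product of $\ell$-adic Lie groups. Kammeyer, Kionke, Raimbault and Sauer \cite{KKRS} read off the sign of the Euler characteristic from this product, and they ask what happens in rank one, where the congruence subgroup property is false or unknown. There one first has to find out which $\ell$-adic analytic quotients $\widehat\Gamma$ has in addition to the congruence ones. The simplest candidates are extensions of a congruence quotient by an algebraic representation $V$. They exist precisely when $H^1(\Lambda,V)\neq0$ for a suitable subgroup $\Lambda$ of finite index.

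For real hyperbolic lattices there are geometric tools to study all subgroups of finite index. For complex hyperbolic lattices defined by division algebras, such as the groups of fake projective planes, the known theorems which use the division algebra rest on automorphic forms. They apply to congruence subgroups only.

\subsection{Main results}
In this paper we prove a vanishing theorem for these lattices which holds for every subgroup of finite index. Throughout, $n\geq 2$. We write $S^k$ for the $k$-th symmetric power of the standard representation of $\SU(n,1)$.

\begin{theorem}\label{thm:main}
Let $\Gamma\le\SU(n,1)$ be an arithmetic lattice of the second type, defined by the algebra $B$ over the CM field $E$. Let $w$ be a place of $E$ over a prime $p$ at which $B$ is not split. Let $\delta$ be the index of $B_w$ and let $f=[E_w:\Q_p]$. Then
\[ H^1(\Gamma,V)=0 \]
for every irreducible complex representation $V$ of $\SU(n,1)$, except possibly for $S^k$ and its dual with $0\le k\le\delta^2(f-1)$.

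In particular, if $f=1$, then $H^1(\Gamma,V)=0$ for every nontrivial irreducible $V$. This is always the case if $E$ is imaginary quadratic.
\end{theorem}

We recall the terminology. Let $F$ be a totally real number field and $E$ a totally imaginary quadratic extension. Let $B$ be a central simple $E$-algebra of degree $n+1$ with an involution $*$ which induces complex conjugation on $E$. Put $\alg G=\SU(B,*)$. Assume that $\alg G$ gives $\SU(n,1)$ at one real place $\tau$ of $F$ and is compact at the others. The \emph{arithmetic lattices} in $\SU(n,1)$ are, up to conjugation, the subgroups commensurable with a group $\alg G(\mathcal O_F)$. Such a lattice is of the \emph{first type} if $B$ is a matrix algebra over $E$, and of the \emph{second type} otherwise. Lattices of the second type are cocompact. For each of them a place $w$ as in the theorem exists, and the numbers $\delta$ and $f$ do not change when we pass to a subgroup of finite index.

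The first type behaves in the opposite way. By work of Kazhdan \cite{Kazhdan}, Borel and Wallach \cite[VIII.5]{BW} and Li \cite{Li}, for each $k$ a cocompact lattice of the first type has a subgroup $\Lambda$ of finite index with $H^1(\Lambda,S^k)\ne0$. So first cohomology separates the two types.

\begin{corollary}\label{cor:types}
A cocompact arithmetic lattice in $\SU(n,1)$ is of the first type if and only if there are infinitely many irreducible representations $V$ such that $H^1(\Lambda,V)\neq0$ for some subgroup $\Lambda$ of finite index, which may depend on $V$.
\end{corollary}

\subsection{Extension to profinite completions and deformations}
The consequence for profinite completions is easiest to state over $\Q$. It says that nilpotent extensions of a congruence quotient are locally direct products.

\begin{theorem}\label{thm:profinite}
Let $F=\Q$ and let $\Gamma\le\alg G(\Q)$ be an arithmetic lattice of the second type. Let $P$ be an $\ell$-adic analytic quotient of $\widehat\Gamma$ through which the natural map $\widehat\Gamma\to\alg G(\Q_\ell)$ factors. If the kernel of $P\to\alg G(\Q_\ell)$ is virtually nilpotent, then the Lie algebra of $P$ is the direct sum of a nilpotent ideal and an ideal isomorphic to the Lie algebra of $\alg G(\Q_\ell)$.
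\end{theorem}

We also obtain infinitesimal forms of superrigidity. Call a representation of $\Gamma$ \emph{algebraic} if it is restricted from $\SU(n,1)$.

\begin{theorem}\label{thm:rigid}
In the situation of Theorem~\ref{thm:main}, suppose that $f=1$.
\begin{enumerate}[(i)]
\item Every finite-dimensional complex representation of $\Gamma$ with algebraic composition factors has the form $\bigoplus_i V_i\otimes U_i$, with $V_i$ algebraic and $U_i$ unipotent.
\item Let $\rho\colon\SU(n,1)\to H$ be a homomorphism of Lie groups and let $\mathfrak z\subseteq\mathfrak h$ be the centralizer of its image in the Lie algebra of $H$. Then $H^1(\Gamma,\mathfrak h)=H^1(\Gamma,\R)\otimes\mathfrak z$. If $\mathfrak z=0$, then $\rho|_\Gamma$ is locally rigid.
\end{enumerate}
\end{theorem}

\subsection{Towards trivial coefficients}
Our method does not reach $k=0$. For $k\ge1$ the group $H^1(\Gamma,S^k)$ has a single Hodge type, and this is what the proof exploits. The group $H^1(\Gamma,\C)$ has two. So we do not decide whether a lattice of the second type can have positive virtual first Betti number; see \cite{Kapovich} and \cite[Remark~28]{LIP} for this question. We also say nothing about semisimple representations that are not algebraic. For these reasons the results below do not remove the congruence subgroup property from the main theorem of \cite{KKRS}. Finally, we do not know whether the exceptions allowed for $f>1$ and $k\geq 1$ actually occur.

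\subsection{Comments on earlier work}
The following results are the closest to Theorem~\ref{thm:main}.
\begin{enumerate}
\item Raghunathan \cite{Raghunathan} proved that for a cocompact lattice $\Gamma\le\SU(n,1)$ and an irreducible representation $V$, one has $H^1(\Gamma,V)=0$ unless $V$ or its dual is some $S^k$. The first type shows that arguments at the real place cannot go further.
\item For congruence subgroups of the second type, vanishing theorems in low degree are due to Rapoport and Zink \cite{RZ} and Rogawski \cite{Rogawski} for $n=2$, and to Clozel \cite{Clozel} under ramification hypotheses on $B$. They include trivial coefficients. Rapoport and Zink already use the bad reduction at a ramified place.
\item The description of $H^1(\Gamma,S^k)$ by twisted symmetric differentials is known; see Zucker \cite{Zucker81} and Kim and Zhang \cite{KZ}. Klingler \cite{Klingler} used Hodge theory to prove local rigidity for certain embeddings of arbitrary cocompact lattices.
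\item Two further ideas are borrowed. Galois representations were attached to noncongruence subgroups by Scholl \cite{Scholl}, in the case of $\mathrm{SL}_2(\mathbb Z)$. Detecting a holomorphic form on a rational translate of a smaller ball goes back to Oda \cite{Oda}.
\end{enumerate}

\subsection{Outline}
Section~\ref{sec:slopes} contains the main work, which is the bound on $k$. In Section~\ref{sec:conclusion} we deduce the results stated above. In Section~\ref{sec:surfaces} we compute all cohomology groups for $n=2$ and $f=1$, and we apply this to fake projective planes.

\section{Hodge numbers and Frobenius slopes at a ramified place}\label{sec:slopes}

We keep the notation of Theorem~\ref{thm:main}. Restriction to a subgroup of finite index is injective on cohomology in characteristic zero. So we may shrink $\Gamma$ freely, and we assume that it is a neat subgroup of $\alg G(F)$. The dual of $S^k$ is its complex conjugate, so the two have first cohomology of the same dimension. What we have to prove is therefore the following.

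\begin{theorem}\label{thm:technical}
If $k\ge1$ and $H^1(\Gamma,S^k)\neq0$, then $k\le\delta^2(f-1)$.
\end{theorem}

The plan is as follows. The ball quotient $X$ of $\Gamma$ is defined over a number field, and $S^k$ occurs in the cohomology of an abelian scheme over $X$. Thus $H^1(\Gamma,S^k)$ is a Galois representation, whether or not $\Gamma$ is a congruence subgroup. It has a single, extremal Hodge type (Lemma~\ref{lem:hodge}). Class field theory turns this into an upper bound for the average slope of Frobenius at a place over $w$ (Proposition~\ref{prop:upper}). On the other hand, we construct a smaller ball quotient $Z$ whose algebra is a division algebra at $w$ (Lemma~\ref{lem:subfield}) and on which the cohomology does not vanish (Lemma~\ref{lem:restriction}). Over $Z$ the relevant $p$-divisible groups have no \'etale part (Lemma~\ref{lem:slopes}). This gives a lower bound for the slopes which grows with $k$ (Proposition~\ref{prop:lower}). The lower bound is checked point by point, so we never need an integral model of $X$ or $Z$.

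We begin with the algebra that will define $Z$. An algebra with an involution of the second kind is split at each finite place which is fixed by conjugation, and it has the same index at conjugate places \cite[(3.1)]{KMRT}. In particular $w\neq\overline w$.

We shall use Landherr's classification; see \cite[Ch.~10, \S6]{Scharlau} and \cite[Proposition~2.6]{Kottwitz86}. Let $\dagger$ be an involution of the second kind on a central simple $E$-algebra. Consider invertible elements $h=h^\dagger$ up to the congruence $h\sim g^\dagger hg$. Two such elements are congruent if and only if they are congruent at every place $u$ of $F$. If $u$ splits in $E$, there is one local class. If $u$ is real, the local classes are given by the signature. If $u$ is finite and does not split, there are two local classes, distinguished by the norm residue symbol $(\Nrd h,E/F)_u$. A family of local classes, almost all trivial, comes from a global element if and only if the product of its symbols is $1$.

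\begin{lemma}\label{lem:subfield}
Put $m=(n+1)/\delta$. There are a totally real extension $F'/F$ of degree $m$ and an $E$-embedding of $E'=E\otimes_FF'$ into $B$ such that
\begin{enumerate}[(i)]
\item the involution $*$ restricts to complex conjugation on $E'$;
\item for each place $w'$ of $E'$ over $w$ we have $E'_{w'}=E_w$, and the centralizer $B'$ of $E'$ becomes a division algebra of degree $\delta$ over $E'_{w'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a finite place of $F$ which does not split in $E$, the involution $*$ is adjoint to a hermitian form of dimension $n+1$. If $n+1$ is even, let $T$ be the finite set of such places at which this form is not hyperbolic. Otherwise put $T=\emptyset$.

By weak approximation and Krasner's lemma there is a totally real field $F'$ of degree $m$ over $F$ with the following properties. The place under $w$ and all places in $T$ split completely in $F'$. Each other place of $F$ over which $B$ ramifies has only one extension to $F'$. Then $B\otimes_EE'$ has local index $\delta$ over $w$, and all its local indices divide $(n+1)/m=\delta$. Hence its index is $\delta$. So $E'$ embeds in $B$, and (ii) holds for every embedding.

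Fix an embedding. By \cite[(4.14)]{KMRT}, complex conjugation on $E'$ extends to an involution $\dagger$ of $B$. We have $x^*=h^{-1}x^\dagger h$ for some invertible $h=h^\dagger$. It suffices to show that $h$ is congruent to an element of $B'$. Indeed, if $g^\dagger hg\in B'$, then $(gyg^{-1})^*=g\overline yg^{-1}$ for all $y\in E'$, so the embedding conjugated by $g$ satisfies (i).

We first find, for each place $u$ of $F$, a hermitian element $h'_u\in B'\otimes_FF_u$ which is congruent to $h$ in $B\otimes_FF_u$. We take $h'_u=1$ whenever $h\sim1$ at $u$. This covers all split places and almost all others. If $u$ is real, the hermitian elements of $B'\otimes_FF_u$ are block diagonal matrices, and they realize every signature. If $u$ is finite and nonsplit, we use
\begin{equation}\label{eq:symbols}
(\Nrd_Bh'_u,E/F)_u=\prod_{u'\mid u}(\Nrd_{B'}h'_u,E'/F')_{u'},
\end{equation}
which holds at all places by the functoriality of norm residue symbols. If some $u'\mid u$ does not split in $E'$, both values of \eqref{eq:symbols} can be realized. Otherwise $u\notin T$, and $E'\otimes_FF_u$ contains an idempotent $e$ with $e+e^\dagger=1$. Then $\dagger$ is hyperbolic at $u$ and $n+1$ is even. So $*$ is hyperbolic at $u$ as well, and $h\sim1$ at $u$.

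By \eqref{eq:symbols} and the product formula for $\Nrd h$, the symbols of the $h'_u$ over all places of $F'$ have product $1$. So their classes come from a hermitian element $h'\in B'$. It is congruent to $h$ in $B$ at every place, hence globally.
\end{proof}

Next we set up the abelian scheme. Let $\Qb\subseteq\C$ be the field of algebraic numbers. For an embedding $\sigma\colon E\to\Qb$ write $B\otimes_{E,\sigma}\C=\End(V_\sigma)$. The involution $*$ is adjoint to a hermitian form on $V_\sigma$. Fix an embedding $\sigma_0$ over $\tau$ and scale the form on $V_{\sigma_0}$ to have signature $(n,1)$. Let $\Ball$ be the ball of negative lines in $V_{\sigma_0}$ and put $X=\Gamma\backslash\Ball$.

Choose $\iota\colon\Qb\to\Qb_p$ such that $\iota\sigma_0$ induces the place $w$. Let $\ord$ be the valuation of $\Qb_p$ with $\ord(p)=1$. The set
\[ \Sigma=\{\sigma\colon E\to\Qb\ :\ \iota\sigma\text{ induces }w\} \]
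has $f$ elements. Since $w\ne\overline w$, it contains no two conjugate embeddings. So we can choose a CM type $\Psi$ of $E$ with $\Sigma\subseteq\Psi$.

Let $\Gamma$ act on the $\Q$-vector space $B$ by left multiplication. For each $\sigma$ choose a primitive idempotent $e_\sigma$ in the factor $B\otimes_{E,\sigma}\Qb$ of $B\otimes_\Q\Qb$, so that $(B\otimes_\Q\C)e_\sigma\cong V_\sigma$. Each $z\in\Ball$ defines a Hodge structure of weight one on $B$ which is stable under right multiplication. It is determined by
\[ V_{\sigma_0}^{1,0}=z,\qquad V_{\sigma_0}^{0,1}=z^\perp,\qquad V_\sigma=V_\sigma^{0,1}\quad\text{for }\sigma\in\Psi\smallsetminus\{\sigma_0\}. \]
These structures are polarized by $\Tr_{E/\Q}(b\Trd(x^*yc))$, where $b=-\overline b\in E$ and $c=c^*\in B$ are chosen with suitable signs and signatures at the real places.

This is a PEL datum \cite[\S\S5, 8]{Kottwitz92}. After shrinking $\Gamma$, the manifold $X$ is a finite \'etale cover of a component of the corresponding fine moduli variety. Finite \'etale covers of a variety over $\Qb$ are defined over $\Qb$. So $X$ is a smooth projective variety over $\Qb$, and it carries an abelian scheme $\pi\colon A\to X$ on which an order of $B$ acts. The variation $R^1\pi_*\Q$ is the one just described. We write $\cV_\sigma$ for its summand cut out by $e_\sigma$, with coefficients in $\Qb$ or in a field containing $\Qb$.

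The space $H^1(X,S^k\cV_\sigma)$ has a Hodge decomposition of weight $k+1$. Its part of type $(a,k+1-a)$ is the first hypercohomology of the $a$-th graded piece of the de Rham complex of $S^k\cV_\sigma$, and the decomposition is compatible with the Leray spectral sequence of the fibre power $A^k\to X$ \cite{Zucker79}. We call the numbers $a$ that occur the \emph{Hodge weights}. Let $L$ be the tautological line bundle on $X$, whose fibre at $z$ is the line $z$. Then $L^{n+1}$ is the canonical bundle, so $L$ is ample.

\begin{lemma}\label{lem:hodge}
Let $k\ge1$.
\begin{enumerate}[(i)]
\item The only Hodge weight of $H^1(X,S^k\cV_{\overline\sigma_0})$ is $k+1$, and this space is isomorphic to $H^0(X,S^{k+1}\Omega^1_X\otimes L^{-k})$.
\item The only Hodge weight of $H^1(X,S^k\cV_{\sigma_0})$ is $0$.
\item For $\sigma\in\Sigma\smallsetminus\{\sigma_0\}$, the Hodge weights of $H^1(X,S^k\cV_\sigma)$ lie in $\{0,1\}$.
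\end{enumerate}
\end{lemma}

\begin{proof}
The variation $\cV_{\overline\sigma_0}$ is dual to $\cV_{\sigma_0}$ up to a Tate twist. The tangent space of $\Ball$ at $z$ is $\Hom(z,V_{\sigma_0}/z)$. Hence
\[ \gr^1\cV_{\overline\sigma_0}=\Omega^1_X\otimes L^{-1},\qquad \gr^0\cV_{\overline\sigma_0}=L^{-1}, \]
and the graded connection is the tautological map, up to sign. The $a$-th graded piece of the de Rham complex of $S^k\cV_{\overline\sigma_0}$ therefore has the terms
\[ \Omega^j_X\otimes S^{a-j}\Omega^1_X\otimes L^{-k},\qquad 0\le a-j\le k, \]
in degree $j$, with the Koszul differential.

For $1\le a\le k$ this is a complete Koszul complex, so it is exact. For $a\ge k+2$ it begins in degree at least two. For $a=0$ it consists of $L^{-k}$, and $H^1(X,L^{-k})=0$ by Kodaira vanishing, because $n\ge2$ and $k\ge1$. For $a=k+1$ it begins in degree one, where its kernel is $S^{k+1}\Omega^1_X\otimes L^{-k}$. This proves (i), and (ii) follows by complex conjugation. In (iii) the variation $S^k\cV_\sigma$ has the single type $(0,k)$, so only $a=0$ and $a=1$ can contribute in degree one.
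\end{proof}

An embedding $E'\subseteq B$ as in Lemma~\ref{lem:subfield} splits $V_{\sigma_0}$ into an orthogonal sum of $\delta$-dimensional eigenspaces $V_{\sigma'}$, indexed by the extensions $\sigma'$ of $\sigma_0$ to $E'$. Exactly one of them, say $V_{\sigma_0'}$, is indefinite. Its negative lines form a ball $\Ball'\subseteq\Ball$ of dimension $\delta-1\geq1$. Put
\[ Z=(\Gamma\cap\SU(B',*))\backslash\Ball'. \]
This manifold is compact, since $B'$ is a division algebra. Left multiplication by $E'$ preserves the Hodge structures over $\Ball'$. So an order of $E'$ acts on the pullback $A_Z$ and commutes with the action of $B$. Like $X$, the manifold $Z$ is a finite \'etale cover of a component of a PEL moduli variety. Hence $Z$, the map $Z\to X$ and the action of $E'$ are defined over $\Qb$. Let $\cV'$ be the summand of $\cV_{\sigma_0}|_Z$ on which $E'$ acts through $\sigma_0'$. Restriction and projection give a map
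\[ r\colon H^1(X,S^k\cV_{\sigma_0})\longrightarrow H^1(Z,S^k\cV'). \]

\begin{lemma}\label{lem:restriction}
If $k\geq 1$ and $H^1(\Gamma,S^k)\ne0$, then the embedding $E'\subseteq B$ can be chosen such that $r\ne0$.
\end{lemma}

\begin{proof}
We consider the complex conjugate of $r$. By Lemma~\ref{lem:hodge}, its source is $H^0(X,S^{k+1}\Omega^1_X\otimes L^{-k})$. The computation for $a=k+1$ in that lemma is valid in every positive dimension. So the part of Hodge weight $k+1$ of the target is $H^0(Z,S^{k+1}\Omega^1_Z\otimes L^{-k})$, and the map is the pullback of sections.

Let $s\ne0$ be a section on $X$. It is a homogeneous polynomial function on tangent vectors of $\Ball$, with values in $L^{-k}$. Fix a tangent line $\xi$ of $\Ball'$. The group $\SU(n,1)$ is transitive on the tangent lines of $\Ball$, and $\alg G(F)$ is dense in it. So $s$ does not vanish on $g\xi$ for some $g\in\alg G(F)$. The embedding conjugated by $g$ still satisfies Lemma~\ref{lem:subfield}, and its ball is $g\Ball'$.
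\end{proof}

We now fix such an embedding and pass to \'etale cohomology. Let $K\subseteq\Qb$ be a finite Galois extension of $\Q$ which contains $\sigma_0(E)$ and over which all the varieties, maps and endomorphisms above are defined. Choose a prime $\ell\ne p$ and regard $\Qb$ as a subfield of $\Qb_\ell$. Then $\cV_\sigma$ and $\cV'$ define lisse $\Qb_\ell$-sheaves on $X$ and $Z$ over $K$, and $r$ is $\Gal(\Qb/K)$-equivariant. Let $v$ be the place of $K$ induced by $\iota$, let $q$ be the order of its residue field, and let $\varphi\in\Gal(\Qb_p/K_v)$ lift the geometric Frobenius. For $\alpha\in\Qb$ we abbreviate $\ord(\iota\alpha)$ to $\ord\alpha$.

\begin{proposition}\label{prop:upper}
Let $M\neq0$ be a subquotient of the Galois representation $H^1(X_{\Qb},S^k\cV_{\sigma_0})$, where $k\ge1$. Then $\det(\varphi\mid M)$ is algebraic, and
\[ \ord\det(\varphi\mid M)\le\frac{f-1}{f}\,\dim M\,\ord q. \]
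\end{proposition}

\begin{proof}
The space $H^1(X,S^k\cV_\sigma)$ is the image of an idempotent $\varepsilon_\sigma$ on $H^{k+1}(A^k)$ which is a $\Qb$-linear combination of endomorphisms of the $K$-variety $A^k$. Indeed, multiplication by integers on the individual factors separates the K\"unneth and Leray components, and so cuts out $H^1(X,(R^1\pi_*\Qb)^{\otimes k})$. On this space we apply $e_\sigma^{\otimes k}$ and symmetrize.

By Faltings' theorem \cite{Faltings}, the cohomology of $A^k$ is Hodge--Tate at the places over $\ell$, and the Hodge--Tate decomposition is functorial. We normalize the weights so that $H^2(\mathbb P^1)$ has weight $1$. The embeddings $K\to\Qb_\ell$ are the elements $\kappa\in\Gal(K/\Q)$. The multiplicity of $a$ as a weight of $H^1(X_{\Qb},S^k\cV_{\sigma_0})$ at $\kappa$ is the dimension of
\[ \varepsilon_{\sigma_0}\bigl(H^{k+1-a}(A^k,\Omega^a)\otimes_{K,\kappa}\Qb\bigr). \]
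Extend $\kappa$ to $\Qb$ and apply $\kappa^{-1}$ to the scalars. This replaces the embedding $\kappa$ by the inclusion, and it replaces $e_{\sigma_0}$ by a primitive idempotent in the factor belonging to $\kappa^{-1}\sigma_0$. So the weights at $\kappa$ are the Hodge weights of $H^1(X,S^k\cV_{\kappa^{-1}\sigma_0})$.

The character $\det M$ is therefore Hodge--Tate. Let $h_\kappa$ be its weight at $\kappa$, and let $D\le\Gal(K/\Q)$ be the decomposition group of $v$. The group $D$ acts transitively on $\Sigma$. For $\kappa\in D$, Lemma~\ref{lem:hodge} gives $h_\kappa=0$ if $\kappa^{-1}\sigma_0=\sigma_0$, and $h_\kappa\le\dim M$ otherwise. Hence
\begin{equation}\label{eq:average}
\frac1{|D|}\sum_{\kappa\in D}h_\kappa\le\frac{f-1}{f}\dim M .
\end{equation}

By Tate's theorem, a Hodge--Tate character is locally algebraic, with exponents given by its weights \cite[Ch.~III and its Appendix]{Serre}. Let $y\in K$ generate a power $v^t$ of the prime ideal $v$. We evaluate $\det M$ on the principal id\`ele $y$. The inertia groups away from $\ell$ have finite image, and a power of $y$ is close to $1$ at the places over $\ell$. So global reciprocity gives
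\[ \det(\varphi\mid M)^t=\zeta\prod_{\kappa\in\Gal(K/\Q)}\kappa(y)^{h_\kappa} \]
with a root of unity $\zeta$. (For $H^2(\mathbb P^1)$ this reads $q^t=\pm N_{K/\Q}(y)$, which confirms the signs.) We have $\ord\kappa(y)=t\ord(q)/|D|$ for $\kappa\in D$, and $\ord\kappa(y)=0$ otherwise. Together with \eqref{eq:average} this proves the proposition.
\end{proof}

It remains to use the ramification of $B$. Let $w'$ be the place of $E'$ induced by $\iota\sigma_0'$. It lies over $w$.

\begin{lemma}\label{lem:slopes}
Let $x$ be a closed point of $Z_{K_v}$. Let $q_x$ be the order of the residue field of the local field $K_v(x)$, and let $\alpha$ be an eigenvalue of a lift of geometric Frobenius on the stalk of $\cV'$ at $x$. Then $\alpha$ is an algebraic integer, and
\[ \ord(j\alpha)\ge\frac{\ord q_x}{\delta^2f} \]
for every embedding $j\colon\Qb\to\Qb_p$ such that $j\sigma_0'$ induces $w'$.
\end{lemma}

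\begin{proof}
The commuting actions of $E'$ and $B$ generate an algebra $M_m(D')$ of endomorphisms of $A_x$, where $D'$ is $B'$ or its opposite. So $A_x$ is isogenous to $A_1^m$, where $A_1$ is an abelian variety with $D'\subseteq\End(A_1)\otimes\Q$ and
\[ 2\dim A_1=(\dim_\Q B)/m=\dim_\Q D'. \]
The assertion is not affected by a finite extension of $K_v(x)$, so we may assume that $A_1$ has semistable reduction. The character group of the toric part of the reduction, tensored with $\Q$, is a $D'$-module of dimension at most $\dim A_1$ over $\Q$. Since $D'$ is a division algebra, this module is zero. So $A_1$ has good reduction $\overline A_1$, and $\alpha$ is an eigenvalue of the Frobenius endomorphism $\phi$ of $\overline A_1$. In particular it is an algebraic integer.

Let $\mathcal G$ be the $w'$-part of the $p$-divisible group of the abelian scheme extending $A_1$. It is defined up to isogeny and has height $\dim_{\Q_p}D'_{w'}=\delta^2f$. It is not \'etale. Indeed, the $\sigma_0'$-part of the Hodge bundle of $A_Z$ has positive rank, so the $\iota\sigma_0'$-eigenspace of the cotangent space of $A_1$ over $\Qb_p$ is nonzero. The rational Tate module of the maximal \'etale quotient of $\mathcal G$ is thus a $D'_{w'}$-module of dimension less than $\delta^2f$ over $\Q_p$. By Lemma~\ref{lem:subfield}, $D'_{w'}$ is a division algebra, so this module is zero. Hence all slopes of the special fibre of $\mathcal G$ are positive. Each slope is a fraction whose denominator is at most the height, so it is at least $1/(\delta^2f)$.

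Each element of the commutative algebra $E'[\phi]$ has the same characteristic polynomial on the $\ell$-adic cohomology and on the Dieudonn\'e module of $\overline A_1$ \cite[Ch.~V]{Demazure}. So the same characters of $E'[\phi]$ occur in both. The character given by $\sigma_0'$ and $\alpha$ occurs in the former. Its composite with $j$ therefore occurs in the latter, and it occurs in the $w'$-part because $j\sigma_0'$ induces $w'$. By Manin's theorem \cite[Ch.~V]{Demazure}, the number $\ord(j\alpha)/\ord q_x$ is a slope of the special fibre of $\mathcal G$.
\end{proof}

To pass from points to cohomology we use the integrality theorem of Deligne and Esnault \cite[Theorem~0.2]{DE}. Let $Y$ be a scheme of finite type over a $p$-adic field and let $\mathcal C$ be an $\ell$-adic sheaf on $Y$, where $\ell\ne p$. Suppose that at every closed point of $Y$ the eigenvalues of a lift of geometric Frobenius on the stalk are algebraic integers. The theorem says that the same is then true on each $H^i_c(Y_{\Qb_p},\mathcal C)$. No hypothesis on the reduction of $Y$ is made. The result applies to $\Qb_\ell$-sheaves by restriction of the coefficient field.

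\begin{proposition}\label{prop:lower}
Every eigenvalue $\lambda$ of $\varphi$ on $H^1(Z_{\Qb},S^k\cV')$ is algebraic and satisfies
\[ \ord\lambda\ge\frac{k}{\delta^2f}\ord q. \]
\end{proposition}

\begin{proof}
A power of the prime ideal $w'$ is principal. Taking a suitable rational power of the image of a generator under $\sigma_0'$, we obtain an algebraic integer $\beta$ with the following valuations. It is a unit away from $p$. For $j\colon\Qb\to\Qb_p$, the number $\ord(j\beta)$ equals $\ord(q)/(\delta^2f)$ if $j\sigma_0'$ induces $w'$, and it equals $0$ otherwise.

Let $x$ be a closed point of $Z_{K_v}$ with $q_x=q^d$. By Lemma~\ref{lem:slopes}, every Frobenius eigenvalue of $\cV'$ at $x$ is $\beta^d$ times an algebraic integer. Since $\beta$ is an $\ell$-adic unit, there is an unramified $\ell$-adic character of $\Gal(\Qb_p/K_v)$ which sends $\varphi$ to $\beta^{-k}$. The twist of $S^k\cV'$ by this character satisfies the hypothesis of the integrality theorem. As $Z$ is projective, it follows that $\lambda\beta^{-k}$ is an algebraic integer. Now take $j=\iota$.
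\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Choose $Z$ as in Lemma~\ref{lem:restriction} and let $M\neq0$ be the image of $r$ in \'etale cohomology. It is a quotient of $H^1(X_{\Qb},S^k\cV_{\sigma_0})$ and a subrepresentation of $H^1(Z_{\Qb},S^k\cV')$. Propositions~\ref{prop:lower} and~\ref{prop:upper} give
\[ \frac{k}{\delta^2f}\le\frac{\ord\det(\varphi\mid M)}{\dim M\,\ord q}\le\frac{f-1}{f}. \qedhere \]
\end{proof}

\section{Conclusion of main results}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:types}]
By Raghunathan's theorem \cite{Raghunathan}, only the representations $S^k$ and their duals can have first cohomology. Theorem~\ref{thm:technical} excludes these for $k>\delta^2(f-1)$. If $E$ is imaginary quadratic, then $w\ne\overline w$ means that $p$ splits in $E$, so $f=1$.

The list of exceptions is the same for all subgroups of finite index. This gives one implication of the corollary. The other is the nonvanishing theorem for the first type quoted in the introduction.
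\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profinite}]
The Lie algebra $\mathfrak g$ of $\alg G(\Q_\ell)$ is absolutely simple and $\Gamma$ is Zariski dense. So the image of $P$ in $\alg G(\Q_\ell)$ is open. By Levi's theorem the Lie algebra of $P$ is $\mathfrak n\rtimes\mathfrak g$, where $\mathfrak n$ is the nilpotent Lie algebra of the kernel.

Suppose that $\mathfrak g$ acts nontrivially on $\mathfrak n$. A $\mathfrak g$-invariant complement of $[\mathfrak n,\mathfrak n]$ generates $\mathfrak n$. So $\mathfrak n/[\mathfrak n,\mathfrak n]$ has a nontrivial irreducible quotient $W$. Since $\alg G$ is simply connected, $W$ is an algebraic representation of $\alg G$ over $\Q_\ell$. The surjection $\mathfrak n\rtimes\mathfrak g\to W\rtimes\mathfrak g$ integrates to a homomorphism
\[ P_0\longrightarrow W\rtimes\alg G(\Q_\ell) \]
on an open subgroup $P_0\le P$. It has open image, and for small $P_0$ its second component is the given map.

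Let $\Lambda\le\Gamma$ be the preimage of $P_0$. The first component is a cocycle $\Lambda\to W$. Over $\Qb_\ell\cong\C$, the representation $W$ is a sum of nontrivial irreducible representations. So $H^1(\Lambda,W)=0$ by Theorem~\ref{thm:main}. Hence the image of $\Lambda$ lies in a conjugate of $\alg G(\Q_\ell)$. As $\Lambda$ is dense in $P_0$, the same holds for the image of $P_0$, which is then not open. This contradiction shows that $[\mathfrak g,\mathfrak n]=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
(i) Let $V$ and $V'$ be nonisomorphic irreducible algebraic representations. Then $\Hom(V,V')$ has no trivial summand, so
\[ \Ext^1_\Gamma(V,V')=H^1(\Gamma,\Hom(V,V'))=0. \]
It follows that a representation with algebraic composition factors is the direct sum of blocks, each with only one type of composition factor. Passing to a block is an exact functor.

Let $W$ have all composition factors isomorphic to $V$. Let $U(W)$ be the block of $\Hom(V,W)$ which belongs to the trivial representation. Then $U(W)$ is unipotent, the functor $U$ is exact, and $U(V)=\C$. The evaluation map $V\otimes U(W)\to W$ is natural, and it is an isomorphism for $W=V$. By induction on the length it is always an isomorphism.

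(ii) The $\SU(n,1)$-module $\mathfrak h$ is the direct sum of $\mathfrak z$ and a module without trivial summands. The latter has no first cohomology by Theorem~\ref{thm:main}. If $\mathfrak z=0$, local rigidity follows from Weil's criterion \cite{Weil}.
\end{proof}

\section{The cohomology of surfaces of the second type}\label{sec:surfaces}

For $n=2$, Theorem~\ref{thm:main} determines the cohomology in all degrees. Let $V_{a,b}$ be the irreducible representation of $\SU(2,1)$ whose highest weight has coordinates $(a,b)$ with respect to the fundamental weights.

\begin{theorem}\label{thm:surfaces}
Let $\Gamma\le\SU(2,1)$ be a torsion-free arithmetic lattice of the second type with $f=1$, and let $X=\Gamma\backslash\Ball$. If $(a,b)\ne(0,0)$, then $H^i(\Gamma,V_{a,b})=0$ for $i\neq2$, and
\[ \dim H^2(\Gamma,V_{a,b})=\frac{(a+1)(b+1)(a+b+2)}{2}\,\chi(\Gamma). \]
For $k\ge1$, the bundle $\mathcal E_k=S^{k+1}\Omega^1_X\otimes L^{-k}$ has cohomology only in degree one, and
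\[ \dim H^1(X,\mathcal E_k)=\frac{(k+1)(k+2)}{6}\,\chi(\Gamma). \]
\end{theorem}

\begin{proof}
Degree zero vanishes by Zariski density, and degree one by Theorem~\ref{thm:main}. Poincar\'e duality for the closed four-manifold $X$ gives the vanishing in degrees three and four. So $\dim H^2(\Gamma,V_{a,b})$ is the Euler characteristic of the local system, which is $\chi(\Gamma)\dim V_{a,b}$.

For $n=2$, the graded de Rham complex of index $k+1$ in the proof of Lemma~\ref{lem:hodge} has two terms and a surjective differential. So it is quasi-isomorphic to $\mathcal E_k$, placed in degree one. Thus $H^i(X,\mathcal E_k)$ is a Hodge component of $H^{i+1}(\Gamma,(S^k)^*)$, and it vanishes for $i\neq1$. The bundle on $\mathbb P^2$ which corresponds to $\mathcal E_k$ is $S^{k+1}\Omega^1\otimes\mathcal O(k)$. By Bott's theorem it has Euler characteristic $-(k+1)(k+2)/2$. Hirzebruch's proportionality principle multiplies this number by $\chi(\Gamma)/3$.
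\end{proof}

\begin{example}
By the classification of Prasad and Yeung \cite{PY} and Cartwright and Steger \cite{CS}, the group of every fake projective plane is arithmetic of the second type, and its field $F$ is $\Q$ or real quadratic. So $\delta=3$ and $f\le2$. Let $\Gamma$ be any lattice in $\SU(2,1)$ whose image in $\PU(2,1)$ is commensurable with such a group. Then $H^1(\Gamma,S^k)=0$ for all $k\ge10$.

If $F=\Q$, as for Mumford's plane with $E=\Q(\sqrt{-7})$, the vanishing holds for all $k\geq 1$. Suppose in this case that $\Gamma$ maps isomorphically onto a subgroup of index $d$ in the group of the plane. Then $\chi(\Gamma)=3d$, and the standard representation has
\[ H^1(\Gamma,\C^3)=0,\qquad \dim H^2(\Gamma,\C^3)=9d, \]
whether or not $\Gamma$ is a congruence subgroup.
\end{example}

\end{document}
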